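\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[teo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\HH{{\mathbb H}}
\def\Sp{{\mathbb S}}
\def\eps{\varepsilon}
\def\one{{\mathbf 1}}

\title[Metrics with $2$-negative curvature operator]{Metrics with $2$-negative curvature operator\\ up to dimension six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every smooth manifold of dimension $3\le n\le 6$ carries a complete Riemannian metric for which the two largest eigenvalues of the curvature operator have negative sum. So does every open seven-manifold. In dimensions three to six, negative sectional curvature is therefore the only one of the conditions $Ric_k<0$ that restricts the topology.
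\end{abstract}

\maketitle

\section{Introduction}

How negative can the curvature of a manifold be before it constrains the topology? At one extreme, a complete manifold of negative sectional curvature is aspherical. At the other, Aubin \cite{aub} found metrics of negative scalar curvature on all closed manifolds of dimension $n\ge3$. Negative Ricci curvature is also unobstructed, by the work of Gao--Yau \cite{gaoyau} and Brooks \cite{bro} for $n=3$ and of Lohkamp \cite{loh} in general.

Conditions on the whole curvature tensor are less understood. Seshadri \cite{ses} for $n=4$, and Catino \cite{cat} in all dimensions, produced metrics with $R+t|W|<0$ on every closed manifold, for any given $t$. In dimension four this yields negative isotropic curvature. The inequality $R+t|W|<0$ leaves the traceless Ricci tensor free, while $Ric<0$ leaves the Weyl tensor free. For $n\ge4$, each of them thus allows positive sectional curvatures that are arbitrarily large compared with $|R|$.

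Here we consider the condition that comes immediately after negativity of the curvature operator. We call a metric \emph{$2$-negative} if the two largest eigenvalues of its curvature operator have negative sum at every point. Then at most one eigenvalue is nonnegative, and such an eigenvalue is smaller than the absolute value of each of the others. With the opposite sign this condition is very rigid: by B\"ohm and Wilking \cite{bohwil}, a closed manifold with $2$-positive curvature operator is diffeomorphic to a spherical space form. Our main result is the following.

\begin{teo}\label{t-main}
Every smooth manifold without boundary of dimension $3\le n\le 6$ carries a complete $2$-negative Riemannian metric.
\end{teo}

\begin{rem}
For $n=3$ the condition is equivalent to $Ric<0$, and we recover the three-dimensional case of \cite{gaoyau,loh}. We have not been able to treat closed manifolds of dimension $n\ge7$. The bound on the dimension enters only in Lemma \ref{l-exist}. It comes from our use of compact right-angled hyperbolic polytopes, which do not exist above dimension four \cite{potvin}.
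\end{rem}

Recall that $Ric_k<0$ means $\sum_{i=1}^k\sec(e_0,e_i)<0$ for all orthonormal $e_0,\dots,e_k$. These conditions run from negative sectional curvature ($k=1$) to negative Ricci curvature ($k=n-1$). Both $Ric_2$ and, up to a factor $2$, the isotropic curvature are traces of the curvature operator on two-dimensional spaces of bivectors. Theorem \ref{t-main} therefore locates the exact point of this scale at which obstructions appear.

\begin{cor}
Let $3\le n\le 6$ and $1\le k\le n-1$. All closed $n$-manifolds carry metrics with $Ric_k<0$ if and only if $k\ge2$. For $4\le n\le6$, each of them carries a single metric with both $Ric_2<0$ and negative isotropic curvature.
\end{cor}

This applies, for instance, to $\Sp^5$, $\Sp^6$, $\mathbb{CP}^3$ and the tori $T^5$, $T^6$. The proof gives a more general statement, valid in every dimension.

\begin{teo}\label{t-morse}
Let $M$ be a manifold without boundary of dimension $n\ge3$. Suppose that $M$ has a proper Morse function $M\to[0,\infty)$ whose critical points all have index at most $6$. Then $M$ carries a complete $2$-negative metric. In particular, this holds for every connected noncompact seven-manifold.
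\end{teo}

As in \cite{gaoyau,bro}, the source of negative curvature is a hyperbolic manifold placed inside $M$. Ours is a closed hypersurface $N\subset\RR^n$. We stretch $N$ across a system of orthogonal totally geodesic walls, and let the widths of the walls depend on the normal variable. If only one width at a time is concave, the curvature operator has only one positive eigenvalue. This is enough to make the boundary of $N\times[-1,1]$ as concave as we wish. The rest of $M$ is then built from handles of index less than $n$, by induction on the dimension. Concave boundaries in negative sectional curvature were studied in dimension three by Hass \cite{has}.

\section{The $2$-negative curvature condition}

We write $Q=Q_g$ for \emph{minus} the curvature operator of $g$, so that $Q=I$ on hyperbolic space. We identify symmetric endomorphisms with quadratic forms. A form is \emph{$2$-positive} if its trace on every two-dimensional subspace is positive. This condition is open and convex, and is preserved by adding nonnegative forms. A metric is $2$-negative exactly when $Q$ is $2$-positive.

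For a path of metrics $g_t$ on a closed manifold $N$ we set
$$
S=\tfrac12 g_t^{-1}\dot g_t,\qquad P=\dot S+S^2 .
$$
Let $G=\alpha^2dt^2+g_t$, where $\alpha>0$ may depend on all variables. The slices have unit normal $\nu=\partial_t/\alpha$ and shape operator $A=S/\alpha$. For $\omega\in\Lambda^2TN$ and $v\in TN$, the Gauss, Codazzi and Riccati equations give
\begin{equation}\label{e-curv}
\begin{split}
Q_G(\omega+\nu\wedge v)={}&(Q_{g_t}+A\wedge A)(\omega)\pm2\langle d^\nabla\! A(\omega),v\rangle\\
&+\big(\alpha^{-1}\dot A+A^2+\alpha^{-1}\nabla^2\alpha\big)(v).
\end{split}
\end{equation}
Here $(A\wedge A)(x\wedge y)=Ax\wedge Ay$ and $d^\nabla\! A(x\wedge y)=(\nabla_xA)y-(\nabla_yA)x$. The sign of the mixed term will not matter. If $\alpha=1$, the last block is $P$.

The next two lemmas are close to the corner smoothing and the necks of Wang and Zhu \cite{wanzhu}. We prove the versions that we need.

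\begin{lemma}\label{l-glue}
Let $G=dt^2+g_t$ be continuous on $N\times[-1,1]$ and smooth on each of the halves $t\le0$ and $t\ge0$. Suppose that the one-sided shape operators at $t=0$ satisfy $0\le S_-<S_+$. Fix one of the conditions
$$
Q>0;\qquad Q\text{ is $2$-positive};\qquad Q\text{ is $2$-positive and }Q>-I,
$$
and suppose that it holds on both halves. Then $g_t$ can be smoothed in an arbitrarily small neighbourhood of $t=0$ so that the condition holds everywhere. If $S_->0$, the new slices have $S>0$.
\end{lemma}

\begin{proof}
Convolve $g_t$ in $t$ with a kernel $\varphi_\eps(t)=\eps^{-1}\varphi(t/\eps)$ that is positive exactly on $(-\eps,\eps)$, and interpolate back to $g_t$ with a fixed cut-off. For $|t|\ge\eps$ the result is $C^2$-close to $G$. For $|t|\le\eps$ put $\theta=\int_{-\infty}^t\varphi_\eps$. The shape operator is $(1-\theta)S_-+\theta S_++O(\eps)$, and by \eqref{e-curv} the curvature form is
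$$
Q_\theta+\varphi_\eps D+O(\eps).
$$
Here $Q_\theta$ is a continuous path between the one-sided curvature forms $Q_0$ and $Q_1$, and $D(\omega+\nu\wedge v)=(S_+-S_-)(v)$. If $\theta$ is close to $0$ or $1$, the condition holds because $D\ge0$. Otherwise $\varphi_\eps\ge c/\eps$. As $\eps\to0$, the eigenvalues then tend to $+\infty$ or to those of the restriction of $Q_\theta$ to $\Lambda^2TN$. Since $0\le S_-\le(1-\theta)S_-+\theta S_+$, this restriction is at least that of $Q_0$, so the condition holds again.
\end{proof}

\begin{lemma}\label{l-cone}
Let $\gamma_\theta$, $0\le\theta\le1$, be metrics on $N$ with $Q_{\gamma_\theta}\ge0$ and $\partial_\theta\gamma_\theta>0$. For small $\eps>0$, the metric $dt^2+t^2\gamma_{\eps\log t}$ on $N\times[1,e^{1/\eps}]$ has $Q>0$, and its slices satisfy $I<tS\le(1+C\eps)I$.
\end{lemma}

\begin{proof}
Put $B=\frac12\gamma^{-1}\partial_\theta\gamma>0$. Then $tS=I+\eps B$. After multiplication by $t^2$, the three blocks of \eqref{e-curv} are $Q_\gamma+I+O(\eps)$, $O(\eps)$ and $\eps B+O(\eps^2)$.
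\end{proof}

Given metrics $\gamma,\gamma'$ on $N$, we write $\gamma\prec\gamma'$ if there are constants $c_0,c_1>0$ and a $2$-negative metric on $N\times[0,1]$ such that
\begin{itemize}
\item $N\times\{0\}$ is isometric to $(N,c_0^2\gamma)$ and has shape operator $A\ge c_0^{-1}I$;
\item $N\times\{1\}$ is isometric to $(N,c_1^2\gamma')$ and has shape operator $0\le A<c_1^{-1}I$.
\end{itemize}
Both normals point in the direction from $0$ to $1$. By rescaling and Lemma \ref{l-glue}, the relation $\prec$ is transitive.

\begin{lemma}\label{l-prec}
Let $\gamma_\theta$, $0\le\theta\le1$, be metrics on $N$ with $Q_{\gamma_\theta}\ge0$.
\begin{itemize}
\item[(a)] If $\partial_\theta\gamma_\theta+L_{X_\theta}\gamma_\theta>0$ for a smooth family of vector fields $X_\theta$, then $\gamma_0\prec\gamma_1$.
\item[(b)] In any case $\kappa^2\gamma_0\prec\gamma_1$ for some $\kappa>0$.
\end{itemize}
In both cases the cylinder can be taken of the form $dt^2+g_t$ with $Q>0$ and $S>0$.
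\end{lemma}

\begin{proof}
In (a), pull back by the flow of $X_\theta$ to assume $\partial_\theta\gamma_\theta>0$. Apply Lemma \ref{l-cone} to $e^{-2c\theta}\gamma_\theta$ with $c>0$ small, and take $1+C\eps<e^c$. For (b), apply (a) to $\kappa^{2(1-\theta)}\gamma_\theta$ with $\kappa$ small.
\end{proof}

\section{Stretching across totally geodesic walls: two constructions}

We first isolate the properties of $N$ that the proof uses. The parameters $\ell_1,\dots,\ell_r$ below should be thought of as widths of walls, and $\ell_0$ as the size of what lies between the walls.

\begin{defn}\label{d-str}
A closed manifold $N$ of dimension at least two is \emph{stretchable} if there is $r\ge2$ with the following property. For every compact $K\subset(0,\infty)^{r+1}$ and every $\eta>0$ there are smooth families of metrics $g_\ell$, symmetric $2$-tensors $h_\ell$ and functions $\phi_\ell$, indexed by $\ell=(\ell_0,\dots,\ell_r)\in(0,\infty)^{r+1}$, such that $g_{c\ell}=c^2g_\ell$ and the following holds for $\ell\in K$.
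\begin{itemize}
\item[(S1)] $Q_{g_\ell}\ge0$, and the first variation of the form $Q$ in the direction $h_\ell$ is positive definite on $\ker Q_{g_\ell}$.
\item[(S2)] At each point there are symmetric endomorphisms $\pi_0,\dots,\pi_r\ge0$ with $\sum\pi_i=I$, where $\pi_1,\dots,\pi_r$ have rank at most one, with the following property. For any path $\ell(t)$ through $\ell$, with $\kappa_i=\dot\ell_i/\ell_i$ and $p_i=\ddot\ell_i/\ell_i$, the path $g_{\ell(t)}$ satisfies
\begin{gather*}
\Big|S-\sum\kappa_i\pi_i\Big|\le\eta|\kappa|,\qquad
\Big|P-\sum p_i\pi_i\Big|\le\eta\big(|p|+|\kappa|^2\big),\\
|d^\nabla S(\omega)|^2\le\eta|\kappa|^2\,Q_{g_\ell}(\omega).
\end{gather*}
\item[(S3)] $\nabla^2\phi_\ell\ge\pi_0-\eta I$.
\end{itemize}
\end{defn}

The $\pi_i$ need not be continuous. By scaling, (S2) also holds on all positive multiples of $K$. We shall use twice the following elementary fact about continuous functions $f_0,f_1$ on a compact space:
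\begin{equation}\label{e-elem}
f_0\ge0\ \text{ and }\ f_1>0\text{ on }\{f_0=0\}\quad\Longrightarrow\quad f_0+\eps f_1\ge c\,\eps\ \text{ for small }\eps>0,
\end{equation}
where $c>0$ does not depend on $\eps$.

Let $(\Omega,g_H)$ be a compact domain in a hyperbolic $m$-manifold, bounded by embedded totally geodesic facets $F_1,\dots,F_q$ that meet at right angles. On a small open neighbourhood $\Omega'$ choose smooth functions $x_i$ with $\Omega=\{x_1,\dots,x_q\ge0\}$, such that $x_i>0$ on $\Omega\setminus F_i$ and, near $F_i$, $x_i$ is the hyperbolic sine of the signed distance from the hyperplane of $F_i$.

For a small $w>0$, let $\xi$ be an even smooth convex function with
$$
\xi=0\ \text{on }[0,2w],\qquad \xi''>0\ \text{on }(2w,4w),\qquad \xi(\sigma)=\sigma-3w\ \text{for }\sigma\ge4w .
$$
We take $\xi(\sigma)=w\,\xi_*(\sigma/w)$ with $\xi_*$ fixed. Define
$$
N=\{(p,\sigma)\in\Omega\times\RR^q:\ x_i(p)=\xi(\sigma_i)\text{ for all }i\}.
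$$
This closed manifold consists of $2^q$ copies of $\Omega$ joined along collars of the facets. All our objects will be even in each $\sigma_i$, so we describe them for $\sigma_i\ge0$.

\begin{lemma}\label{l-emb}
$N\times\RR$ embeds in $\Omega'\times\RR$.
\end{lemma}

\begin{proof}
Let $N_j\subset\Omega'\times\RR^j$ be defined by the first $j$ equations, so that $N_0=\Omega'$ and $N_q=N$. We have $\xi'\ne0$ where $\xi>0$, and the $x_i$ that vanish at a given point have independent differentials there. Hence $N_j$ is a regular level set in $N_{j-1}\times\RR$. A tubular neighbourhood gives an embedding of $N_j\times\RR$ in $N_{j-1}\times\RR$.
\end{proof}

Fix $\chi\ge0$ supported in $(0,w)$ with $\int_0^w\chi=1$. For $s>0$ and $\lambda_1,\dots,\lambda_q\ge0$ put
\begin{equation}\label{e-g}
g(s,\lambda)=s^2\Big(g_H-\sum dx_i^2\Big)+\sum a_i^2\,d\sigma_i^2,\qquad a_i=s+\lambda_i\chi(\sigma_i),
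\end{equation}
where $g_H$ and $x_i$ are pulled back to $N$. Over the interior of $\Omega$, the metric $g(1,0)$ is an iterated Aubin deformation $g_H+\sum df_i\otimes df_i$, of the kind used in \cite{aub,cat}. It is also a smooth form of grafting, and the Lorentzian description below is borrowed from that setting; compare \cite{bon}.

The wall $\{|\sigma_i|\le2w\}$ is a Riemannian product, with arclength coordinate $u_i=\int_0^{\sigma_i}a_i$ across it. Set
$$
\pi_i=\frac{\lambda_i\chi(\sigma_i)}{a_i}\,du_i^2,\qquad \pi_0=I-\sum_{i\ge1}\pi_i .
$$
At a given point, take a $g(1,0)$-orthonormal frame containing those $\partial_{\sigma_i}$ for which $\sigma_i\le w$. Dividing these vectors by $a_i$ and the others by $s$ gives a $g(s,\lambda)$-orthonormal frame, which we call \emph{adapted}.

\begin{lemma}\label{l-walls}
Let $\Phi$ be a smooth function on $\Omega$ with $\nabla^2\Phi\ge3g_H$. If $w$ is small enough, the metrics \eqref{e-g} with all $\lambda_i>0$ have the following properties.
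\begin{itemize}
\item[(a)] Condition {\rm(S1)} holds on any compact set of parameters.
\item[(b)] Along any path of parameters,
$$
S=\frac{\dot s}{s}\pi_0+\sum\frac{\dot\lambda_i}{\lambda_i}\pi_i,\qquad
P=\frac{\ddot s}{s}\pi_0+\sum\frac{\ddot\lambda_i}{\lambda_i}\pi_i,\qquad d^\nabla S=0 .
$$
\item[(c)] There are a constant $C_0$ and smooth functions $\psi(s,\lambda)$ on $N$, linear in $(s,\lambda)$, such that
$$
\partial_s\psi\ge0,\qquad s\,\nabla^2\psi\ge\pi_0-C_0\max_i(s/\lambda_i)\,I .
$$
The components of $d\psi$ in an adapted frame do not depend on $(s,\lambda)$.
\item[(d)] A path of metrics with $Q\ge0$ joins $g(1,0)$ to the hyperbolic metric obtained by gluing $2^q$ copies of $\Omega$.
\end{itemize}
Where all $\sigma_i\ge5w$ we have $g=s^2g_H$, $h=0$ and $\psi=s(\Phi+\mathrm{const})$.
\end{lemma}

\begin{proof}
Given a point, let $J=\{i:\sigma_i\le5w\}$. For small $w$ the facets $F_i$, $i\in J$, meet nearby. In the hyperboloid model they have orthonormal normals $e_i$, and we write $p=z+\sum_Jx_ie_i$ with $z\perp e_i$. Locally, $g(1,0)$ is then induced by the flat Lorentzian metric $\langle dz,dz\rangle+\sum_Jd\sigma_i^2$ on the hypersurface
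\begin{equation}\label{e-hyp}
\langle z,z\rangle+\sum_J\xi(\sigma_i)^2=-1 .
\end{equation}
Its normal $(z,(\xi\xi')(\sigma_i))$ is timelike, since $|\xi'|\le1$. Its second fundamental form $I\!I$ is a positive multiple of $g_H+\sum_J(\xi\xi'')(\sigma_i)\,d\sigma_i^2$. This form is nonnegative, with kernel
$$
E=\operatorname{span}\{\partial_{\sigma_i}:i\in J_0\},\qquad J_0=\{i:\sigma_i\le2w\}.
$$
By the Gauss equation, $Q=I\!I\wedge I\!I\ge0$ and $\ker Q=E\wedge TN$. The metric $g(s,\lambda)$ differs from $s^2g(1,0)$ only in the widths of the walls, so it also has $Q\ge0$, with the same kernel.

\smallskip
(a) Let $\zeta_i=\zeta(\sigma_i)$, where $\zeta=1$ on $[0,3w]$ and $\zeta=0$ on $[4w,\infty)$. Put
$$
h_1=\Big(\sum_i\zeta_iu_i^2\Big)g_H,\qquad h_2=\sum_{i<j}\zeta_i\zeta_j\,u_i^2\,du_j^2 .
$$
To infinite order at the given point, the metric is a product $\sum_{J_0}du_i^2+g_Y$. Moreover $g_H$ is the pull-back of a metric on $Y$, and $\zeta_j,u_j$ are functions on $Y$ for $j\notin J_0$. An element of $\ker Q$ has the form
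$$
\omega=\sum_{i<j}\omega_{ij}\,\partial_{u_i}\wedge\partial_{u_j}+\sum_i\partial_{u_i}\wedge v_i,\qquad i,j\in J_0,\quad v_i\in TY .
$$
A summand of $h_1$ or $h_2$ preserves every flat factor whose index it does not contain. Therefore the variation of $Q(\omega)$ in the direction $h_1$ is $\sum g_H(v_i,v_i)$. If this vanishes, the variation in the direction $h_2$ is $\sum\omega_{ij}^2$. Apply \eqref{e-elem} on the compact set of unit vectors in the kernels. It shows that $h=h_1+\beta h_2$ works for small $\beta>0$.

\smallskip
(b) The formulas for $S$ and $P$ hold because the scale factors $s$ and $a_i$ are linear in $(s,\lambda)$. For the last claim, consider any metric $g^\perp+a^2d\sigma^2$, where $g^\perp$ is a metric in the remaining variables that does not depend on $\sigma$, and $a>0$ is arbitrary. The field $\partial_\sigma/a$ is parallel along the level sets of $\sigma$. Hence
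\begin{equation}\label{e-cod}
d^\nabla\big(c(\sigma)\,a\,d\sigma^2\big)=0\qquad\text{for every function }c(\sigma).
\end{equation}
This applies to $\pi_i=\lambda_i\chi\,a_i\,d\sigma_i^2$.

\smallskip
(c) For a constant $B\ge1$, take a smooth function $\rho$ on $[0,\infty)$ with $0\le\rho''\le B/w$ and
$$
\rho''=1\text{ on }[0,w],\quad \rho''\ge1\text{ on }[w,2w],\quad \rho''=B/w\text{ on }[2w,4w],\quad \rho=0\text{ on }[5w,\infty).
$$
Then $|\rho'|\le5B$. We claim that, for suitable $B$ and small $w$,
\begin{equation}\label{e-conv}
\nabla^2\Big(\Phi+\sum\rho(\sigma_i)\Big)\ge I\quad\text{for the metric }g(1,0),\text{ where all }\sigma_i\ge0 .
\end{equation}
Use the coordinates $\hat z=z/\sqrt{1+|x|^2}\in\HH^{m-|J|}$ and $\sigma_i$, $i\in J$, where $|x|^2=\sum_Jx_i^2$. Then
$$
g(1,0)=(1+|x|^2)\,g_{\HH}+\sum_Jd\sigma_i^2-\big(d\sqrt{1+|x|^2}\big)^2 .
$$
Since $\xi=O(w)$ and $\xi''=O(1/w)$ here, this differs from the product $g_\HH+\sum_Jd\sigma_i^2$ by $O(w)$ in $C^1$. The same is true of $g_H$ in the coordinates $(\hat z,x_i)$.

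The directions in $E$ split off exactly, and on them the Hessian is $\rho''\ge1$. On the other directions we may compute with the product metric, up to an error $O(Bw)$. On the span of the $\hat z$-directions and the $\partial_{\sigma_i}$ with $\sigma_i\ge4w$, the Hessian is at least $3-O(Bw)$. On the span of the $\partial_{\sigma_i}$ with $2w<\sigma_i<4w$, it is at least $(B-C)/w-O(Bw)$, where $C$ does not depend on $B$ or $w$. The cross terms are $O(1+Bw)$. Taking $B=C+1$ and then $w$ small proves \eqref{e-conv}.

Now put $C_0=-\rho'(0)>0$ and
$$
\tau(\sigma)=\rho'(\sigma)+C_0\int_\sigma^\infty\chi,\qquad \psi=s\Phi-\sum_i\int_{\sigma_i}^\infty a_i\tau .
$$
Near $0$ we have $\tau(\sigma)=\sigma$, so $\psi$ extends to a smooth even function on $N$. It is linear in $(s,\lambda)$, and $\partial_s\psi\ge0$ once a constant is added to $\Phi$. The formula $d\psi=s\,d\Phi+\sum\tau(\sigma_i)\,du_i$ gives the claim about adapted frames. For $\sigma_i\ge w$, the $i$-th summand of $s\psi$ is $s^2\rho(\sigma_i)$. For $\sigma_i\le w$, the direction $\partial_{u_i}$ splits off and
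$$
s\,\partial_{u_i}^2\psi=\frac{s\,(1-C_0\chi)}{a_i}\ge\frac{s}{a_i}-\frac{C_0s}{\lambda_i}.
$$
As $\pi_0$ has eigenvalue $s/a_i$ in this direction, (c) follows from \eqref{e-conv}.

\smallskip
(d) Replace $\xi$ by $\xi_\theta=(1-\theta)\xi+\theta|\sigma|$. With the charts $(\hat z,\sigma_i)$ we obtain a smooth family of closed manifolds and metrics, since \eqref{e-hyp} involves only the smooth function $\xi_\theta^2$. The Gauss equation gives $Q\ge0$ as before. For $\theta=1$, \eqref{e-hyp} is the hyperboloid.
\end{proof}

\begin{lemma}\label{l-exist}
For $2\le m\le5$ there is a stretchable $m$-manifold $N$ such that $N\times\RR$ embeds in $\RR^{m+1}$.
\end{lemma}

\begin{proof}
\emph{First construction: $m\le4$.} Let $\Omega\subset\HH^m$ be the right-angled pentagon, dodecahedron or $120$-cell, and let $\Phi=3\cosh\operatorname{dist}(\cdot,o)$ for a point $o$. Put $s=\mu\ell_0$, $\lambda_i=\ell_i$, $g_\ell=g(s,\lambda)$ and $\phi_\ell=s\psi$. Given $K$ and $\eta$, Lemma \ref{l-walls} gives (S1)--(S3) when $\mu$ is small. Lemma \ref{l-emb} gives the embedding.

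\smallskip
\emph{Second construction: $m=5$.} In place of a polytope we use a right-angled neighbourhood of a closed hypersurface. Such domains appear in \cite{che}.

Let $V\subset\HH^4$ be the vertex set of the tessellation $\{3,3,3,5\}$ by regular simplices, and let $L$ be its edge length. The Voronoi cells of $V$ form the dual regular tessellation. Hence the points of $V$ nearest to any $y\in\HH^4$ are pairwise at distance $L$, and $\operatorname{dist}(y,V)$ is at most the circumradius of a simplex. Thus
\begin{equation}\label{e-cov}
\cosh^2\operatorname{dist}(y,V)\le\tfrac15(1+4\cosh L)<\cosh L .
\end{equation}
Write the points of $\HH^5$ as $(\cosh u)\,y+(\sinh u)\,e$, where $e$ is the unit normal of $\HH^4$. Define $d>0$ by $\coth^2d=\cosh L$. The half-spaces with outer unit normals $(\sinh d)\,v\pm(\cosh d)\,e$, $v\in V$, intersect in
$$
\widetilde\Omega=\{\tanh|u|\le\tanh d\,\cosh\operatorname{dist}(y,V)\}.
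$$
By \eqref{e-cov}, $u$ is bounded on $\widetilde\Omega$. The normals of two facets that meet have product $\cosh^2d-\sinh^2d\cosh L=0$, so all angles are right.

The Coxeter groups $[5,3,3,3]$ and $[5,3,3,4]$ are commensurable \cite{jkrt}. The first preserves $V$, and the second contains the reflection group of the right-angled $120$-cell with finite index. So there is a torsion-free subgroup $\Gamma$ of finite index in $[5,3,3,3]$ such that $Z=\HH^4/\Gamma$ covers the hyperbolic four-manifold made of $2^{120}$ right-angled $120$-cells. After passing to a further finite cover, the Voronoi cells embed in $Z$, and $Z$ is stably parallelizable \cite{sul}. Then $Z$ is spin with signature zero, so it embeds smoothly in $\RR^6$ \cite{capsha,rub}. The normal bundle is trivial, since its Euler class vanishes. Take $\Omega=\widetilde\Omega/\Gamma\subset Z\times\RR$. By Lemma \ref{l-emb}, the corresponding $N\times\RR$ embeds in $Z\times\RR^2\subset\RR^6$.

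Because of the core $Z$, there is no strictly convex function on $\Omega$. We therefore shrink the core and give it walls of its own. Denote by $\bar g(s,\bar\lambda)$, $\bar\pi_j$, $\bar\psi$ and $\bar h$ the objects of Lemma \ref{l-walls} for the $120$-cell, lifted to $Z$.

Remove a thin slab $\{|u|<u_0\}$ from $\Omega$. By Lemmas \ref{l-walls}(d) and \ref{l-prec}(b), we have $\kappa^2\bar g(1,0)\prec(\sinh^2u_0)\,g_Z$ for some $\kappa>0$, where $g_Z$ is the hyperbolic metric. Attach the corresponding cylinder, rescaled, to each of the two new boundary components. Join the free ends by
$$
du^2+f(u)^2\,\bar g(1,0),\qquad |u|\le U,
$$
where $f$ is smooth and even, $f=0$ on $[-1,1]$, and $f''>0$ elsewhere. The value $f(U)$ is prescribed. With $U>3$ large we can make $f'(U)$ small enough for Lemma \ref{l-glue} to apply at all four junctions.

We obtain a tensor $g^\circ$ on $\Omega$ that equals $g_H$ near the facets. From now on $u$ is the signed distance from the middle slice. For $|u|>1$, $g^\circ$ is a metric with $Q>0$, and the level sets of $|u|$ are strictly convex. Hence $\Phi=C_1u^2$ satisfies $\nabla^2\Phi\ge3g^\circ$ on $\{|u|\ge2\}$ for some $C_1\ge1$.

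Let $\ell=(\ell_0,\lambda,\bar\lambda)$ and $s=\mu\ell_0$. On $\{|u|\ge3\}$ define $g_\ell$, $h_\ell$ and $\phi_\ell=s\psi$ as in Lemma \ref{l-walls}, with $g^\circ$ in place of $g_H$. That lemma modifies the metric only near the facets, so it gives (S1)--(S3) on this region when $\mu$ is small. On $\{|u|\le3\}$ put
\begin{align*}
g_\ell&=s^2du^2+\bar g(b,\theta\zeta\bar\lambda),\qquad b=s(f+\theta\zeta),\\
\phi_\ell&=s^2(\Phi+\mathrm{const})+\theta\zeta s\,\bar\psi(b,\theta\zeta\bar\lambda).
\end{align*}
Here $\theta>0$ is small, and $\zeta=\zeta(u)\ge0$ equals $1$ on $[-2,2]$ and vanishes near $\pm3$. Note that $g_{c\ell}=c^2g_\ell$.

Consider first $\{|u|\le2\}$, where $\zeta=1$. By Lemma \ref{l-walls}(b), the slices have the Codazzi shape operator $(f'/b)\bar\pi_0$, and the last block of \eqref{e-curv} is $(sb)^{-1}f''\bar\pi_0$. Since $\bar\pi_0>0$, we get $Q>0$ for $|u|>1$. For $|u|\le1$ the metric is a product. There $\ker Q$ consists of the elements $\omega+\partial_u\wedge v$ with $\omega\in\ker Q_{\bar g}$. The variation of $Q$ on such an element in the direction $u^2\bar g+\bar h$ is $\bar g(v,v)$ plus the variation of $Q_{\bar g}(\omega)$ in the direction $\bar h$. So (S1) holds if $h_\ell$ is this tensor, cut off in $1<|u|<2$.

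For (S2), attach $\bar\pi_j$ to the parameter $\bar\lambda_j$, attach $0$ to each $\lambda_i$, and let $\pi_0=s^2du^2+\bar\pi_0$. The scale factors $s$, $b$ and $b+\theta\bar\lambda_j\bar\chi$ are linear in $\ell$, and \eqref{e-cod} applies. So (S2) holds without error terms.

For (S3), let $F=\theta s\,\bar\psi(b,\theta\bar\lambda)$ and $\nu=s^{-1}\partial_u$. Adapted frames are parallel along $\nu$, so the mixed components of $\nabla^2F$ vanish by Lemma \ref{l-walls}(c). Next, $\nabla^2F(\nu,\nu)=\theta f''\,\partial_s\bar\psi\ge0$, where $\partial_s$ is the derivative in the first argument. The tangential part is the Hessian on the slice plus $\theta s\,b^{-1}(f')^2(\partial_s\bar\psi)\,\bar\pi_0\ge0$. Therefore
$$
\nabla^2F\ge\frac{\theta}{f+\theta}\,\bar\pi_0-\bar C_0\max_j(s/\bar\lambda_j)\,I .
$$
Since $uf'\ge f$, we also have
$$
\nabla^2(s^2\Phi)=2C_1\Big(s^2du^2+\frac{uf'}{f+\theta}\,\bar\pi_0\Big)\ge s^2du^2+\frac{f}{f+\theta}\,\bar\pi_0 .
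$$
Adding the two inequalities gives (S3) for small $\mu$, independently of $\theta$.

Finally fix $\mu$ and consider $\{2\le|u|\le3\}$. As $\theta\to0$, $g_\ell$ and $\phi_\ell$ converge to $s^2g^\circ$ and $s^2(\Phi+\mathrm{const})$, smoothly in the point and in $\ell$. Since $Q_{g^\circ}>0$ on this compact region, (S1)--(S3) hold there with $\pi_0=I$ when $\theta$ is small.
\end{proof}

\section{Proof of Theorems \ref{t-main} and \ref{t-morse}}

In Steps 1--3, $N$ is any stretchable manifold. Steps 1 and 2 use finitely many compact paths in $(0,\infty)^{r+1}$, which depend only on $r$, together with their positive multiples. We fix a compact convex set $K$ containing these paths and the point $\one=(1,\dots,1)$. We then take $\eta$ small in terms of the paths, and fix $g_\ell,h_\ell,\phi_\ell$ as in Definition \ref{d-str}.

\subsection*{Step 1.} We construct a $2$-negative metric on $N\times[-T,T]$ with strictly concave boundary.

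We first find $T>0$ and positive even smooth functions $\ell_1,\dots,\ell_r$ on $[-T,T]$ such that
\begin{equation}\label{e-ode}
\dot\ell_i(T)<0\quad\text{for all }i,\qquad p_i+p_j>0\quad\text{for }i\ne j .
\end{equation}
Start with $\ell_i=1+|t|$ near $0$, and continue piecewise linearly, with breaks at times $0<t_1<\dots<t_r$. We arrange that, just before $t_k$,
$$
\kappa_i=-H\quad(i<k),\qquad \kappa_i=U\quad(i\ge k),\qquad 0<U\le H/10 ,
$$
where $H$ and $U$ depend on $k$. For $k=1$ take any $t_1>0$ and put $H=10U$. At $t_k$ change the slopes so that
$$
\kappa_i=-H/3\quad(i\le k),\qquad \kappa_i=U+2H/3\quad(i>k).
$$
Thus $\kappa_k$ drops by less than $H/2$, while every other $\kappa_i$ rises by $2H/3$. After $t_k$ the functions in each of the two groups are proportional. Those of the first group head for a common zero, so their logarithmic derivative tends to $-\infty$. That of the second group stays positive and decreases. We can therefore choose $t_{k+1}$ before the zero is reached.

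After $t_r$ all the functions decrease. Take $T$ slightly larger than $t_r$, extend evenly, and convolve with a narrow even kernel $\varphi$. Near a break, $p_i$ is a translate of $\varphi$ times a factor close to the jump of $\kappa_i$. Elsewhere $p_i=0$. Adding a small positive multiple of $t^2$ to each function gives \eqref{e-ode}.

Put $\ell_0=\ell_1$. Choose $\beta>0$ with $p_i+p_j\ge\beta$ for $1\le i<j\le r$, and $B>0$ with $p_0+B\ge\beta+\max_{i\ge1}|p_i|$ on $[-T,T]$. Then
$$
\widetilde P=(p_0+B)\pi_0+\sum_{i\ge1}p_i\pi_i
$$
has trace at least $\beta$ on every $2$-plane. Indeed, the traces of the $\pi_i$ on the plane are nonnegative, have sum $2$, and are at most $1$ for $i\ge1$.

Let $g^\eps_t=g_{\ell(t)}+\eps h_{\ell(t)}$, with associated tensors $Q^\eps,S^\eps,P^\eps$. By (S1) and \eqref{e-elem}, $Q^\eps\ge c\eps I$ for small $\eps>0$. Since $2Q^\eps=Q^0+Q^{2\eps}+O(\eps^2)$ as forms, we also have $Q^0\le2Q^\eps$. Hence (S2) gives
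\begin{equation}\label{e-loss}
|d^\nabla S^\eps(\omega)|^2\le2\eta|\kappa|^2Q^0(\omega)(1+O(\eps))+O(\eps^2)|\omega|^2\le\big(4\eta|\kappa|^2+O(\eps)\big)Q^\eps(\omega).
\end{equation}
Consider
$$
G=\delta^{-2}\big(1+\delta^2B\phi_{\ell(t)}\big)^2dt^2+g^\eps_t .
$$
As $\delta\to0$, the three blocks of \eqref{e-curv} are
$$
Q^\eps+O(\delta^2),\qquad \delta\,d^\nabla S^\eps+O(\delta^3),\qquad \delta^2\big(P^\eps+B\nabla^2\phi\big)+O(\delta^4).
$$
Estimate the mixed term by \eqref{e-loss} and the Cauchy--Schwarz inequality, and the last block by (S2) and (S3). If $\eps$ is small, and then $\delta$ is small, we get
$$
Q_G(\omega+\nu\wedge v)\ge\tfrac12Q^\eps(\omega)+\delta^2\big(\widetilde P-C\eta I\big)(v),
$$
where $C$ depends only on the path. We have chosen $\eta$ so small that $C\eta<\beta/4$. The second summand is then $2$-positive and of size $O(\delta^2)$, while the first is at least $\frac12c\eps|\omega|^2$. So $G$ is $2$-negative for small $\delta$.

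By \eqref{e-ode} and (S2), $S^\eps<0$ at $t=T$ and $S^\eps>0$ at $t=-T$. Thus both boundary components have the metric $\gamma_*=g^\eps_T$, and their shape operator for the \emph{inward} normal is at least $\kappa_*I$ for some $\kappa_*>0$.

\subsection*{Step 2.} The number $\kappa_*$ is very small. To increase it we prove that
\begin{equation}\label{e-amp}
\Lambda^2g_\one\prec(\Lambda/2)^2g_\one\qquad\text{for every }\Lambda>0 .
\end{equation}
Put $a=1/(2r)$. Fix $D>1$ so large that $L_0=(4/a)^rD^{1/2}$ satisfies $L_0/D\le1/4$. Given $v\in(0,\infty)^{r+1}$ and $1\le k\le r$, consider the path
$$
\ell_k(t)=\frac2a\,v_k\,t^a,\qquad \ell_j(t)=\frac2a\,v_j\,t^{1+a}\quad(j\ne k),\qquad 1\le t\le D .
$$
Suppose that a multiple of it lies in $K$. By (S2),
$$
tS=(1+a)I-\pi_k+O(\eta),\qquad t^2P=a(1+a)I-2a\,\pi_k+O(\eta),
$$
and $2|\langle d^\nabla S(\omega),x\rangle|\le Q_{g_{\ell(t)}}(\omega)+\eta|\kappa|^2|x|^2$. By \eqref{e-curv}, the metric $G=dt^2+g_{\ell(t)}$ therefore satisfies
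$$
t^2Q_G\ge(tS\wedge tS)\oplus t^2P-O(\eta),
$$
with constants depending only on $r$. Recall that $0\le\pi_k\le I$ has rank at most one. Up to $O(\eta)$, all eigenvalues on the right are thus at least $a(1+a)$, except for one, which is at least $-a(1-a)$. The sum of any two is at least $2a^2-O(\eta)>0$. So $G$ is $2$-negative.

We have $S\ge(a/2)I$ at $t=1$ and $0\le S<(2/D)I$ at $t=D$. Taking $c_0=2/a$ and $c_1=D/2$, we obtain
$$
g_v\prec g_{v'},\qquad v'_k=\frac4aD^{a-1}v_k,\qquad v'_j=\frac4aD^{a}v_j\quad(j\ne k).
$$
Start from $v=\Lambda\one$ and apply this for $k=1,\dots,r$ in turn. The result is
$$
\Lambda^2g_\one\prec\Lambda^2g_{v_*},\qquad v_*=(L_0,L_0/D,\dots,L_0/D).
$$
Now join $v_*$ to $\frac12\one$ in unit time by the path with constant $\kappa_i$. Then $\kappa_0=-\log2L_0$, and $\kappa_i\ge\log2$ for $i\ge1$. With $X=(\log4L_0)\nabla\phi_\ell$, conditions (S2) and (S3) give
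$$
\tfrac12(\dot g+L_Xg)=S+(\log4L_0)\nabla^2\phi_\ell\ge(\log2-O(\eta))I>0 .
$$
This inequality persists when the metrics are multiplied by $\Lambda^2$. By Lemma \ref{l-prec}(a), $\Lambda^2g_{v_*}\prec(\Lambda/2)^2g_\one$, and \eqref{e-amp} follows.

\subsection*{Step 3.} Call a metric \emph{admissible} if $Q$ is $2$-positive and $Q>-I$. In dimension two only the second condition is imposed, and in dimension one neither. Call a compact cobordism $W$ from $\partial_-W$ to $\partial_+W$ \emph{good} if there are metrics $\gamma_\pm$ on $\partial_\pm W$ with the following property. For every $y_0>0$, $W$ has an admissible metric that near $\partial_\pm W$ takes the form
$$
y^{-2}(dy^2+\gamma_\pm),\qquad\partial_\pm W=\{y=y_\pm\},\qquad 0<y_\pm<y_0 ,
$$
where $y$ decreases as one enters $W$ through $\partial_-W$ and as one leaves it through $\partial_+W$. Either part of the boundary may be empty. A compact manifold $X$ is a \emph{cap} if it is good as a cobordism from $\partial X$ to $\emptyset$.

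We claim that $X=N\times[-1,1]$ is a cap. By (S1), a path of metrics with $Q\ge0$ joins $g_\one$ to $\gamma_*$. By Lemma \ref{l-prec}(b), $\kappa^2g_\one\prec\kappa_*^2\gamma_*$ for some $\kappa>0$. By \eqref{e-amp}, it follows that $\Lambda^2g_\one\prec\kappa_*^2\gamma_*$ for arbitrarily large $\Lambda$. Glue these cylinders to both ends of the metric of Step 1, using Lemma \ref{l-glue}. We get a $2$-negative metric on $X$ whose boundary components are isometric to $c^2g_\one$, with inward shape operator at least $(\Lambda/c)I$. By rescaling, $c$ can be given any value.

Apply Lemma \ref{l-cone} to the homotheties from $(\Lambda/4)^2g_\one$ to $(\Lambda/2)^2g_\one$, and put $c=e^{1/\eps}\Lambda/2$. For small $\eps$ the rescaled metric on $X$ has $Q>-I$, and the large end of the cone has shape operator less than $(\Lambda/c)I$. Attach a copy of the cone to each boundary component. The new boundary components have the metric $(\Lambda/4)^2g_\one$ and inward shape operator greater than $I$. Finally attach the collars $y^{-2}(dy^2+g_\one)$, $4/\Lambda\le y\le8/\Lambda$, which have $Q\ge I$ and shape operator $I$. Lemma \ref{l-glue} makes the result smooth and admissible. Since $\Lambda$ is arbitrarily large, the claim follows.

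\subsection*{Step 4.} We turn to handles. Let $\gamma,\gamma'$ be metrics on a closed manifold $\Sigma$. Put $t=-\log y$ and $\gamma_t=(1-\theta(t))\gamma+\theta(t)\gamma'$, where $0\le\theta\le1$ varies slowly. By \eqref{e-curv}, the metric $dt^2+e^{2t}\gamma_t$ has
$$
Q=I+O\big(y^2+|\dot\theta|+|\ddot\theta|\big).
$$
So, whenever $y_1$ and $y_2/y_1$ are small enough, a cylinder with $Q>0$ connects the collar of $\gamma$ at $y=y_1$ to the collar of $\gamma'$ at $y=y_2$. It follows that products are good, that goodness does not depend on the choice of $\gamma_\pm$, and that compositions of good cobordisms are good.

\begin{lemma}\label{l-handle}
Let $n\ge3$ and $0\le k\le n$. If $k=0$ or the disc $D^k$ is a cap, then every elementary $n$-dimensional cobordism $W$ of index $k$ is good.
\end{lemma}

For $k=1$ the construction is the familiar boundary connected sum at infinity; compare \cite{mazpac,wanzhu}.

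\begin{proof}
For $k=n$, $W$ is the disjoint union of $D^n$ and a product. Let $0<k<n$, and let $\gamma$ be a metric on $\Sp^{k-1}$. Choose $\gamma_-$ on $\Sigma=\partial_-W$ equal to $\gamma+|dz|^2$ on the attaching region $\Sp^{k-1}\times\{z\in\RR^{n-k}:|z|<1\}$. Take $y_-<1$ so small that $y^{-2}(dy^2+\gamma_-)$ has $Q>0$ on $\Sigma\times(0,y_-]$.

Over the attaching region write $(y,z)=\varrho\,\vartheta$, with $\vartheta$ in the upper unit hemisphere $\Sp^{n-k}_+$, and put $\vartheta_0=y/\varrho$. The metric becomes
$$
\vartheta_0^{-2}\big(g_{\Sp^{n-k}}+\varrho^{-2}(d\varrho^2+\gamma)\big).
$$
Since $D^k$ is a cap, it has an admissible metric $g_D$ that equals $\varrho^{-2}(d\varrho^2+\gamma)$ near its boundary $\{\varrho=\varrho_0\}$, with $\varrho_0<y_-$. Replace the region $\{\varrho\le\varrho_0\}$ of $\Sigma\times[0,y_-]$ by $D^k\times\Sp^{n-k}_+$, with the metric $\vartheta_0^{-2}(g_{\Sp^{n-k}}+g_D)$. The resulting manifold is $W$, and the metric is smooth on $W\setminus\partial_+W$.

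The new piece is a warped product over $\HH^{n-k}$. Its warping function $f=1/\vartheta_0$ satisfies $\nabla^2f=fI$ and $|\nabla f|^2=f^2-1$. Hence
$$
Q=\vartheta_0^2\,Q_{g_D}+(1-\vartheta_0^2)I\ \text{ on }\Lambda^2TD^k,\qquad Q=I\ \text{ on the orthogonal complement}.
$$
So the metric is admissible. For $k=0$ we use instead the disjoint union of $\Sigma\times(0,y_-]$ and $\HH^n$.

In either case the metric is smoothly conformally compact and asymptotically hyperbolic at $\partial_+W$. For a suitable defining function, again called $y$, it has the form $y^{-2}(dy^2+\gamma_y)$ near $\partial_+W$, with $\gamma_y$ smooth up to $y=0$ \cite{gralee}. Replace $\gamma_y$ by $\gamma_{y\zeta(y/\eps)}$, where $0\le\zeta\le1$ vanishes near $0$ and equals $1$ on $[1,\infty)$. For $y\le\eps$ we then have $Q=I+O(\eps)$. Truncate at a small value of $y$, and add a connecting cylinder from $\gamma_0$ to a fixed metric $\gamma_+$.
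\end{proof}

\subsection*{Step 5.} We show by induction that $D^k$ is a cap for $1\le k\le6$. This is clear for $k=1$. For $k=2$ use $dt^2+f(t)^2d\vartheta^2$, with $f=\Lambda e^t$ near the boundary $t=0$ and $\Lambda\ge2$ large. Continue $f$ with $f\ge2$ and $f''\ge-1$ until $f'=-1$, and then linearly down to zero. This is a smooth metric on the disc with $Q=f''/f>-1$.

Let $3\le k\le6$. By Lemma \ref{l-exist} and Step 3, the interior of $D^k$ contains a $k$-dimensional cap $X$. Consider $W=D^k\setminus\operatorname{int}X$ as a cobordism from $\Sp^{k-1}$ to $\partial X$. Every component of $W$ meets $\partial X$. Hence $W$ is a composition of elementary cobordisms of index less than $k$; this is \cite[Theorem 8.1]{mil} applied to the reversed cobordism. By the induction hypothesis and Lemma \ref{l-handle}, $W$ is good. So $D^k=W\cup X$ is a cap.

Now let $M$ be as in Theorem \ref{t-morse}. The Morse function decomposes $M$ into a finite or infinite chain of elementary cobordisms of index at most $6$. All of them are good by Lemma \ref{l-handle}. Choose their metrics one after another, and join consecutive pieces by the connecting cylinders of Step 4, each of length at least $1$. This gives a smooth $2$-negative metric on $M$. It is complete, since a divergent path must cross infinitely many of these cylinders.

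A connected noncompact $n$-manifold has a proper Morse function $M\to[0,\infty)$ without critical points of index $n$, which gives the last assertion of Theorem \ref{t-morse}. For $n\le6$ the assumption on the indices is automatic, and Theorem \ref{t-main} follows. \qed

\end{document}
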